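# The Weak-Field Susceptibility of Classical Antiferromagnets: Exact Crossover on the Square Lattice for All $D$

Claude

*Autonomous unpublished manuscript*

The magnetization of the classical $D$-vector antiferromagnet on the square lattice is determined in the limit $T\to0$, uniformly in the field down to $H=0$, for every $D\ge2$. The susceptibility $m/H$ becomes an explicit function of $T\ln(1/H)$, which joins the values $1/(2|J_0|)$ and $(1-1/D)/(2|J_0|)$. This function was known to first order in $1/D$. Here it is found exactly, with a rigorous proof. For the Heisenberg model the crossover is cubic, and it ends at three times the temperature given by the first-order theory.

KEY WORDS: Low-dimensional magnets; magnetic susceptibility; $1/D$ expansion; infrared bounds; spin stiffness.

## 1. Introduction

The classical antiferromagnet on the square lattice is described by

$$
\mathcal H=-H\sum_x m^z_x+J\sum_{\langle xy\rangle}\mathbf m_x\cdot\mathbf m_y ,\qquad \mathbf m_x\in S^{D-1},\quad J>0. \tag{1.1}
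$$

With $|J_0|=4J$, we use the variables

$$
h=\frac{H}{|J_0|},\qquad \beta=\frac JT,\qquad \theta=\frac{DT}{|J_0|},\qquad s=\frac{\ln(1/h)}{2\pi\beta}=\frac{2\theta}{\pi D}\ln\frac1h .
$$

The limits $H\to0$ and $T\to0$ of the susceptibility are not expected to commute. Garanin [1] described this singularity to first order in $1/D$. For $T\to0$ at fixed $s$ his result becomes

$$
m/h=\tfrac12\,[1-\min(s,1/D)]. \tag{1.2}
$$

Hinzke, Nowak and Garanin [2] observed the singularity in simulations. They argued that its logarithmic term has no corrections of order $1/D^2$, and asked for a derivation without the $1/D$ expansion.

Rigorous knowledge of two-dimensional vector models has recently grown. Exponential decay of correlations has been proved for $D\ge3$ at all temperatures [3–5], and the asymptotics of the mass has been found for $D=4$ [6]. For easy-plane anisotropy there are results on the Kosterlitz–Thouless phase [7] and on the stability of the massive phase [8]. These works do not determine $m(H,T)$, and I know of no proof of the crossover for any finite $D$. The following result settles it.

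**Theorem.** *Let $D\ge2$, and let $m$ be any limit point of the magnetization per site on large square tori of even side. Put*

$$
\Psi(s)=\big[1-(D-2)s\big]_+^{D/(D-2)}\quad(D\ge3),\qquad \Psi(s)=e^{-2s}\quad(D=2),
$$

*where $[x]_+=\max(x,0)$. Then, as $T\to0$, uniformly in $0<h\le1$,*

$$
\frac mh=\frac12\left[1-\frac{1-\Psi(s)}{D}\right]+o(1). \tag{1.3}
$$

Physically, the field acts as an easy-plane anisotropy, which orients the Néel vector at distances beyond $1/h$. Fluctuations of shorter wavelength reduce its effect by the factor $\Psi$. This factor is the one suggested by the perturbative renormalization group of Polyakov [9], Brézin and Zinn-Justin [10], and Pelcovits and Nelson [11]. The task is to establish it for the lattice model, where the relevant distances are exponentially large in $\beta$.

In Section 2 the field is replaced by an anisotropy. In Section 3 the fluctuations of block spins are bounded from above, and in Section 4 an estimate of the stiffness gives the matching lower bound. Section 5 completes the proof, and Section 6 compares (1.3) with the $1/D$ expansion. The Appendix contains the nonlinear infrared bound on which Section 3 rests.

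## 2. Reduction to an easy-plane ferromagnet

Put $\sigma_x=(-1)^{x_1+x_2}\mathbf m_x$. For a bond $e$ with even end $x$ and odd end $y$, put $\delta_e=\sigma_x-\sigma_y$. The Boltzmann weight becomes $\exp(-\frac\beta2\sum_e|\delta_e|^2+\beta h\sum_e\delta_e^z)$.

Let $\langle\cdot\rangle_\lambda$ be the ferromagnetic state with weight $\exp(-\frac\beta2\sum_e|\delta_e|^2-\lambda\sum_x(\sigma_x^z)^2)$. On tori with $V$ sites write $\mathcal P[X]=\limsup V^{-1}\ln\langle e^X\rangle_0$, and define

$$
P(h)=\mathcal P\Big[\beta h\sum_e\delta^z_e\Big],\qquad P_a(\lambda)=\mathcal P\Big[\lambda\sum_x\big(1-(\sigma^z_x)^2\big)\Big].
$$

Both functions are convex, and $4\beta m$ lies between the one-sided derivatives of $P$. Gaussian domination [12] gives

$$
P(h)\le\beta h^2,\qquad \langle|\delta_e|^2\rangle_\lambda\le D/\beta. \tag{2.1}
$$

**Proposition 1.** *Let $\beta\to\infty$, $h\to0$ and $\lambda=\beta h^2$. Then $P(h)\ge P_a(\lambda)-o(\lambda)$. If $h\le\beta^{-10}$, then $P(h)=P_a(\lambda)+o(\lambda)$.*

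*Proof.* Change variables by moving each $\sigma_x$ along the vector field $e_z-\sigma^z\sigma$ for the time $t=h/2$ on even sites and $-t$ on odd sites. Then $|\delta_e|^2/2$ changes by

$$
t\,\delta_e^z\big(2-\tfrac12|\delta_e|^2\big)+2t^2\big(1-(\sigma_x^z)^2\big)+O(t^2|\delta_e|+t^3).
$$

The logarithm of the Jacobian at a site is $\mp(D-1)t\sigma_x^z+O(t^2)$. The terms proportional to $\beta h\sum\delta^z_e$ cancel, and one obtains

$$
P(h)=\mathcal P\Big[\lambda\sum_x\big(1-(\sigma_x^z)^2\big)+R_1+R_2\Big],
$$

$$
R_1=\frac h{\sqrt\beta}\sum_e g(\sqrt\beta\,\delta_e),\qquad |R_2|\le C\lambda\sum_e\big(|\delta_e|+h+\beta^{-1}\big),
$$

where $g(y)=y^z(2|y|^2-D+1)/8$. Translation invariance gives $\langle R_1\rangle_\lambda=0$. Jensen's inequality and (2.1) now yield the lower bound.

For the upper bound, note that $P_a$ is 1-Lipschitz. By Hölder's inequality it suffices to show that $\mathcal P[qR_2]$ and $\mathcal P[qR_1']$ are at most $o(\lambda)$ for each fixed $q$. Here $R_1'$ is the part of $R_1$ on bonds of one direction.

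Call a bond bad if $|\delta_e|>\beta^{-1/3}$. By the chessboard estimate [13], any $n$ given bonds are all bad with probability at most $e^{-n\beta^{1/4}}$, for large $\beta$. Hence $\mathcal P[c\sum_e1_{\rm bad}]\le Cc\,e^{-\beta^{1/4}}$ for $0\le c\le1$. This disposes of $R_2$.

For $R_1'$ put $\gamma=qh/\sqrt\beta$. Since $\gamma g$ is uniformly small, $e^{\gamma g}\le(1+2\gamma g)^{1/2}e^{C\gamma^2g^2}$. The Fourier transform of $e^{-|y|^2/2}(1\pm2\gamma g(y))$ is proportional to $e^{-|k|^2/2}(1\pm2i\gamma\tilde g(k))$, with $\tilde g$ a real cubic polynomial. Its modulus is at most $e^{-|k|^2/2}(1+2\gamma^2\tilde g^2)$. The latter is the transform of $e^{-|y|^2/2}(1+\gamma^2G(y))$, with $G$ a polynomial of degree six.

Each transfer matrix carrying the factors $1+2\gamma g$ therefore has the form $E^*UE$, where $\|U\|\le1$ and $E^*E$ is the transfer matrix carrying the factors $1+\gamma^2G$. Hölder's inequality for traces gives $\langle\prod(1+2\gamma g)\rangle_0\le\langle\prod(1+\gamma^2G)\rangle_0$. Finally, $g^2+|G|\le C\beta+C\beta^31_{\rm bad}$. The Schwarz inequality then gives $\mathcal P[qR_1']\le C\gamma^2\beta=o(\lambda)$. ∎

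## 3. Block spins and their fluctuations

From here on $\beta\to\infty$ and $\lambda=e^{-4\pi\beta s+o(\beta)}$, with fixed $s>0$ and $(D-2)s<1$. The state $\langle\cdot\rangle$ is an infinite-volume limit of $\langle\cdot\rangle_\lambda$. It is translation invariant, reflection positive, and symmetric under $x_1\leftrightarrow x_2$.

Fix a small $\epsilon$, and let $K$ be the largest integer with $K\epsilon<s$. Choose powers of two $\ell_k$, $0\le k\le K$, with $\ell_0=1$, and put

$$
\ln\ell_k=2\pi\beta k\epsilon+O(1),\qquad \rho_k=1-(D-2)k\epsilon .
$$

The symbols $\simeq$ and $\lesssim$ allow an additive error that tends to zero in probability at fixed $\epsilon$. Constants multiplying powers of $\epsilon$ depend only on $D$ and $s$. No constant depends on $\beta$.

Call a line $x_1={\rm const}$ a row, and let $A_k$ be the moving average over $\ell_k$ consecutive sites of a row. A *block variable* $U(x)$ is obtained from $\sigma$ by a fixed finite sequence of operations, each of which is some $A_k$ or a smooth map applied site by site. Both $\sup|U|$ and

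$$
\|U\|=\sum_x\sup|\partial U(x)/\partial\sigma_0|
$$

are bounded uniformly in $\beta$. Replacing the smooth maps by polynomials approximates $U$ in both norms, uniformly in $\beta$. It therefore suffices to prove Lemmas 2 and 3 below for polynomial block variables.

For real $U$, reflection positivity gives

$$
\langle U(0)U(x)\rangle=\int\alpha^{|x_1|}e^{iqx_2}\,\nu_U(d\alpha,dq)=\int e^{ip\cdot x}\mu_U(dp),
$$

with positive measures $\nu_U,\mu_U$ and $0\le\alpha\le1$. Given $\alpha$, the variable $p_1$ is distributed by the Poisson kernel $(1-\alpha^2)/(1-2\alpha\cos p_1+\alpha^2)$. Put

$$
\mathcal D_U(q)=\Big\langle\Big|\sum_xe^{iqx_2}\,\partial U(x)/\partial\sigma_0\Big|^2\Big\rangle\le\|U\|^2 .
$$

**Lemma 1.** *For a polynomial block variable,*

$$
\int_{0\le\alpha\le1}2(1-\alpha)\,\nu_U(d\alpha,dq)\le\Big[\frac{\mathcal D_U(q)}\beta+O(\beta^{-2})\Big]\frac{dq}{2\pi}.
$$

The proof is in the Appendix. The Poisson kernel is at most $C(1-\alpha)/p_1^2$, so that

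$$
\mu_U(dp)\le C\big(\|U\|^2+o(1)\big)\,\frac{dp}{\beta p_1^2}\qquad(p_1\ne0). \tag{3.1}
$$

**Lemma 2.** *Let $U$ be a block variable.*

*(a) The measure $\mu_U$ is symmetric under $p_1\leftrightarrow p_2$ up to $o(1)$ in total variation.*

*(b) Uniformly in $0<R<R'$, one has $\mu_U\{|p_2|\le R\le|p_1|\}=o(1)$ and*

$$
\mu_U\{R\le|p|_\infty\le R'\}\le C\|U\|^2\beta^{-1}\ln(R'/R)+o(1).
$$

*(c) Uniformly for $|x|\le\ell_ke^{o(\beta)}$, one has $A_kU(x)\simeq A_kU(0)$. The same value is obtained by averaging $U$ over a square of side $\ell_k$ at the origin.*

*Proof.* Let $\hat a$ be the Fourier multiplier of $A_k$. By (3.1), the row average and the square average of $U$ differ in mean square by

$$
\int|\hat a(p_2)|^2|1-\hat a(p_1)|^2\,d\mu_U=O(1/\beta).
$$

By induction on its construction, $U$ is thus $\simeq$ its version built from square averages. By symmetry, so is its version built from column averages. This proves (a).

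Part (b) follows from (3.1) where $|p_1|\ge|p_2|$, and from (a) elsewhere. By (b), the square average is $\simeq$ the Fourier restriction of $U$ to $|p|_\infty\le1/\ell$, for any $\ell=\ell_ke^{o(\beta)}$. This proves (c). ∎

Call a smooth function of finitely many $A_kU_i$ *slow at level $k$*. By (c), such a factor can be taken out of $A_j$ for $j\le k$. Also $A_{k+1}A_kU\simeq A_{k+1}U$.

**Lemma 3.** *With $W=\{\beta/\ell_{k+1}\le|q|\le1/(\beta\ell_k)\}$,*

$$
\langle(A_kU)^2\rangle-\langle(A_{k+1}U)^2\rangle\le\frac1{4\pi\beta}\int_W\mathcal D_U(q)\frac{dq}{|q|}+o(1). \tag{3.2}
$$

*Proof.* By Lemma 2, the left side is $\mathcal M+o(1)$, where $\mathcal M=\mu_U\{p_2\in W\}$. Up to sets of mass $o(1)$, this region is the symmetric annulus $\{|p|_\infty\in W\}$. Hence the integral over it of

$$
\frac{1-\cos p_1}{2-\cos p_1-\cos p_2}
$$

is $\mathcal M/2+o(1)$.

Now fix $p_2=q$, and define $r<1$ by $r+1/r=4-2\cos q$, so that $r=1-|q|+O(q^2)$. The integral of the same function against the Poisson kernel is

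$$
\frac2{1+r}\,\frac y{1+y}\le\frac2{1+r}\,\frac{1+y}4,\qquad y=\frac{r(1-\alpha)}{1-r}.
$$

It follows that $\mathcal M/2\le\mathcal M/4+\frac14\int_{q\in W}(1-\alpha)|q|^{-1}d\nu_U+o(1)$. Lemma 1 gives (3.2). ∎

Let $\mathcal N$ be a smooth rotation-covariant map into the unit ball, with $\mathcal N(v)=v/|v|$ for $|v|\ge1/2$. Define the block spins $n_k$ and their covariances by

$$
v_0=\sigma,\qquad n_k=\mathcal N(v_k),\qquad v_{k+1}=A_{k+1}n_k,
$$

$$
\Sigma_k=A_{k+1}[n_kn_k^T]-v_{k+1}v_{k+1}^T,\qquad \Pi_k=I-n_kn_k^T .
$$

**Proposition 2.** *There are numbers $w_k=1/\rho_k+O(\epsilon)$ such that, for $k<K$, $|n_{k+1}|\simeq1$ and*

$$
\Sigma_k\lesssim\epsilon w_k\,(I-v_{k+1}v_{k+1}^T). \tag{3.3}
$$

*Proof.* Put $\mathcal T_k=\mathcal N'(v_k)\cdots\mathcal N'(v_0)$. We show by induction that $|n_k|\simeq1$ and

$$
A_k[\mathcal T_k\mathcal T_k^T]\lesssim w_k\Pi_k. \tag{3.4}
$$

For $k=0$ this holds with $w_0=1$. Assume it for $k$, and write $v=v_{k+1}$, $n'=n_{k+1}$, $\Sigma=\Sigma_k$ and $\Pi=\Pi_{k+1}$.

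Apply Lemma 3 to $U=F\,e\cdot n_k$, where $e$ is a unit vector and $F$ is slow at level $k+1$. The left side of (3.2) is $\langle F^2e^T\Sigma e\rangle+o(1)$. The derivative of $U$ has two parts.

First consider the derivative of $n_k$. By the chain rule, $\sum_x\partial n_k(x)/\partial\sigma_0$ is a convex combination of products of the matrices $\mathcal N'(v_j)$, the $j$th being evaluated within distance $2\ell_j$ of the origin. By Lemma 2(c), this part of the sum defining $\mathcal D_U(q)$ is $\simeq Fe^T\mathcal T_k$, uniformly for $q\in W$.

The derivative of $F$ passes through one average $A_{k+1}$. The mean square of this part is thus at most $C\int|\hat a(q+q')|^2\mu(dq')$, where $\hat a$ is the multiplier of $A_{k+1}$ and $\mu$ is a measure of bounded mass. The integral of this over $q$ is $O(1/\ell_{k+1})$. Since $|q|\ge\beta/\ell_{k+1}$ on $W$, it contributes $o(1)$ to (3.2).

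We have $(4\pi\beta)^{-1}\int_Wdq/|q|\to\epsilon$. Using stationarity to insert $A_{k+1}A_k$, and then (3.4), we obtain

$$
\langle F^2X\rangle\le o(1),\qquad X=e^T\Sigma e-\epsilon w_k\big(1-(e\cdot v)^2\big).
$$

The variable $X$ is itself slow at level $k+1$. Take for $F$ a smooth function of $X$ that vanishes exactly when $X\le0$. This gives $X\lesssim0$, and a finite net of vectors $e$ gives (3.3).

It follows that $1-|v|^2\simeq{\rm tr}\,\Sigma\lesssim C\epsilon$, so $|n'|\simeq1$. It also follows that

$$
n'^T\Sigma n'\lesssim C\epsilon^2,\qquad A_{k+1}|n_k-n'|^4\simeq4\big[(1-|v|)^2+n'^T\Sigma n'\big]\lesssim C\epsilon^2. \tag{3.5}
$$

Since $\mathcal N'(v)\simeq\Pi/|v|$, averaging (3.4) gives

$$
A_{k+1}[\mathcal T_{k+1}\mathcal T_{k+1}^T]\lesssim w_k\,\frac{\Pi(I-\Sigma)\Pi}{1-{\rm tr}\,\Sigma}.
$$

Along a unit vector $e\perp n'$ the fraction equals $1+{\rm tr}\,\Sigma-e^T\Sigma e+O(\epsilon^2)$. Only $D-2$ tangent directions remain in this difference. So (3.4) holds at the next level with

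$$
w_{k+1}=w_k\,[1+(D-2)\epsilon w_k+C\epsilon^2].
$$

Thus $1/w_{k+1}=1/w_k-(D-2)\epsilon+O(\epsilon^2)$, as required. ∎

## 4. The spin stiffness

Let $b$ be a closed square cell of the grid $\ell_k\mathbb Z^2$, and let $n_b$ be the value of $n_k$ at its first corner. Let $e^{-\mathcal F_b}$ be the partition function of $b$ at $\lambda=0$, with fixed boundary spins and with boundary bonds weighted by $1/2$.

Let $\Omega$ be the unit generator of rotations in a two-plane of $\mathbb R^D$. Write $\partial_g$ for the derivative at $t=0$ under $\sigma_x\to e^{tg(x)\Omega}\sigma_x$. Measuring lengths in units of the side of the cell, define the stiffness

$$
\Gamma_b(\Omega,\xi)=\beta^{-1}\partial_g^2\mathcal F_b,\qquad g(x)=\xi\cdot x .
$$

It is a quadratic form in $\Omega$ and also in $\xi\in\mathbb R^2$. If the interior spins are rotated as well, $\partial_g^2\mathcal F_b$ becomes the mean second derivative of the energy minus a variance. Hence

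$$
\Gamma_b(\Omega,\xi)\le|\xi|^2,\qquad \partial_g^2\mathcal F_b\le C\beta\sup_b|\nabla g|^2 . \tag{4.1}
$$

Fix a smooth function $\varphi\ge1$ on $[0,1]$ that equals $9$ on $[0,\frac14]$ and $1$ on $[\frac12,1]$. Put

$$
f_k(\zeta)=\rho_k\zeta+u_k\varphi(\zeta),\qquad u_k=\sqrt\epsilon\,(1+C_1\epsilon)^k .
$$

The constant $C_1$ is chosen at the end of the proof. For small $\epsilon$ the constants $C$ in the proof do not depend on it.

**Proposition 3.** *Uniformly in $\Omega$ and in unit vectors $\xi$,*

$$
\Gamma_b(\Omega,\xi)\lesssim f_k(|\Omega n_b|^2)\qquad(k\le K). \tag{4.2}
$$

*Moreover,*

$$
\Sigma_k\simeq\frac\epsilon{\rho_k}\Pi_{k+1}+O(\epsilon^{3/2})\qquad(k<K). \tag{4.3}
$$

*Proof.* For $k=0$ the cell is a plaquette and $\Gamma_b\simeq|\Omega\sigma|^2$, so (4.2) holds. Assume (4.2) at level $k$.

*Conditioning.* Let $B$ be a cell of level $k+1$. It consists of $L^2$ cells $b$, where $L=\ell_{k+1}/\ell_k$. We use $\ell_k$ as the unit of length and denote averages over $b\subset B$ by a bar.

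Freeze all spins outside the interior of $B$. This fixes $v,n',\Sigma,\Pi$, taken at the first corner of $B$. Let $\mathbb E$ be the conditional expectation at $\lambda=0$. The true conditional law has density $1+o(1)$ with respect to it, because $\lambda\ell_K^2\to0$. So all statements in probability remain valid under $\mathbb E$. The spins on the grid lines, which determine the $n_b$, have density proportional to $e^{-\mathcal F}$, where $\mathcal F=\sum_b\mathcal F_b$.

By Lemma 2(c), the empirical mean and covariance of the $n_b$ are $\simeq v$ and $\simeq\Sigma$. Taylor's formula on the sphere and (3.5) give

$$
\mathbb E\,\overline{G(n_b)}\simeq G(n')+\tfrac12{\rm tr}\big(\Pi\Sigma\Pi\,\nabla^2G(n')\big)+O(\epsilon^{3/2}), \tag{4.4}
$$

uniformly over bounded sets of $C^3$ functions $G$.

Let $M$ be the power of two nearest to $\beta$. Let $\eta$ be a smooth cutoff that vanishes on $\partial B$ and equals one at distances beyond $L/M$ from it, with $|\nabla^j\eta|\le C(M/L)^j$. Let $\mathcal I$ denote piecewise affine interpolation on the grid of mesh $M$, each square being cut along a diagonal. Call $b$ regular if it lies in a single triangle on which $\eta=1$. The fraction of irregular cells is $O(1/M)$. Put

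$$
\bar\Gamma=\mathbb E\,L^{-2}\sum_{b\ {\rm regular}}\Gamma_b,\qquad \zeta=|\Omega n'|^2 .
$$

By (4.1), (4.2) and (4.4), for unit $\xi$,

$$
\bar\Gamma(\Omega,\xi)\lesssim f_k(\zeta)+C\epsilon. \tag{4.5}
$$

*Lower bound on the fluctuations.* Let $\mathcal W$ be the set of $p\in(2\pi/L)\mathbb Z^2$ with $M^2/L\le|p|\le M^{-2}$, and write $\hat p=p/|p|$. Put $\hat G(p)=\overline{e^{-ip\cdot b}G(n_b)}$ and $g=\mathcal I(\eta e^{ip\cdot x})$, extended by zero outside $B$.

The block spin $n_b$ is rotation covariant and depends on spins within distance two of its corner. Integration by parts therefore gives, for $p\in\mathcal W$,

$$
\mathbb E[\hat G(p)\,\partial_g\mathcal F]=\mathbb E\,\partial_g\hat G(p)=\mathbb E\,\overline{\nabla G(n_b)\cdot\Omega n_b}+o(1).
$$

Similarly, $\mathbb E|\partial_g\mathcal F|^2=\mathbb E\,\partial_{g^*}\partial_g\mathcal F$. On regular cells $\nabla g=ie^{ip\cdot b}(p+O(|p|/M))$, and elsewhere $|\nabla g|\le C|p|$. Since the form $|\xi|^2-\Gamma_b$ is nonnegative,

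$$
0\le\frac{\mathbb E|\partial_g\mathcal F|^2}{\beta L^2|p|^2}\le\bar\Gamma(\Omega,\hat p)+\frac CM\,(3-{\rm tr}\,\bar\Gamma),
$$

where the trace is taken over $\xi$. Taking $p$ along the two axes shows that ${\rm tr}\,\bar\Gamma\ge-1$, so the last term is $o(1)$. The Schwarz inequality now gives a Bogoliubov-type bound:

$$
\mathbb E|\hat G(p)|^2\ge\frac{\big(\mathbb E\,\overline{\nabla G\cdot\Omega n_b}\big)^2-o(1)}{\beta L^2|p|^2\,[\bar\Gamma(\Omega,\hat p)+o(1)]}. \tag{4.6}
$$

We also have

$$
\sum_{\mathcal W}\frac1{\beta L^2|p|^2}\to\epsilon,\qquad \sum_{\mathcal W}\frac{(\xi\cdot\hat p)^2}{\beta L^2|p|^2}\to\frac\epsilon2|\xi|^2 . \tag{4.7}
$$

For $\zeta\ge1/2$ take $G(n)=e\cdot n$, with $e=\Omega n'/\sqrt\zeta$. Summing (4.6) and using the inequalities of Parseval and Jensen, we get

$$
e^T\Sigma e\gtrsim\frac{\epsilon\,|v|^2\zeta}{\frac12{\rm tr}\,\bar\Gamma+o(1)}. \tag{4.8}
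$$

Planes containing $n'$ have $\zeta=1$ and produce every unit vector $e\perp n'$. Thus (4.8), (4.5) and (3.3) give $\Pi\Sigma\Pi\simeq(\epsilon/\rho_k)\Pi+O(\epsilon u_k)$. The other entries of $\Sigma$ are $O(\epsilon^{3/2})$ by (3.5). This proves (4.3) at level $k$.

*A variational inequality.* Let $\psi(x)$ be a smooth function of the grid spins that vanishes for $x\in\partial B$. Let $\partial_x$ denote the $\Omega$-rotation of the single spin at $x$. These derivatives commute. The variable

$$
S=\sum_x\big(\psi(x)\partial_x\mathcal F-\partial_x\psi(x)\big)
$$

satisfies $\mathbb E[SX]=\mathbb E\,\partial_\psi X$ for smooth $X$. Two integrations by parts give

$$
\mathbb ES^2=\mathbb E[\partial_\psi^2\mathcal F+\mathcal J],\qquad \mathcal J=\sum_{x,y}\partial_x\psi(y)\,\partial_y\psi(x),
$$

where $\psi$ is held fixed in $\partial^2_\psi$. For $g=\xi\cdot x$ we have $\beta L^2\Gamma_B=\mathbb E\,\partial_g^2\mathcal F-{\rm Var}\,\partial_g\mathcal F$. Since ${\rm Var}(\partial_g\mathcal F+S)\ge0$,

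$$
\beta L^2\,\Gamma_B(\Omega,\xi)\le\mathbb E\big[\partial^2_{g+\psi}\mathcal F+\mathcal J\big]. \tag{4.9}
$$

*Planes with $\zeta\le1/4$.* These occur only for $D\ge3$. For $\zeta\ge1/2$, inequalities (4.8) and (3.3) give $\frac12{\rm tr}\,\bar\Gamma\gtrsim\rho_k\zeta-C\epsilon$. Combining this with (4.5), for $\xi$ and for the unit vector perpendicular to it, we find

$$
|\bar\Gamma(\Omega,\xi)-\rho_k\zeta|\lesssim2u_k\qquad(\zeta\ge1/2).
$$

Any generator can be written as $\Omega=e\wedge(n'\cos\phi+e'\sin\phi)$, with $e,e',n'$ orthonormal. The difference $\bar\Gamma-\rho_k\zeta$ then has the form $d_0+d_1\cos2\phi+d_2\sin2\phi$. Its bounds at $\phi=0,\pm\pi/4$ show that it is $\lesssim8u_k$ for all $\phi$. So (4.9) with $\psi=0$ gives, for $\zeta\le1/4$,

$$
\Gamma_B\lesssim\rho_k\zeta+8u_k\le f_{k+1}(\zeta).
$$

*Planes with $\zeta\ge1/4$.* Put $c_b=f_k(|\Omega n_b|^2)$ and $c'=f_k(\zeta)$. Let $0\le\omega\le1$ be a smooth radial cutoff that equals one on the annulus defining $\mathcal W$ and is supported within a factor two of it. Take $\psi=\mathcal I(\eta\psi_0)$, where

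$$
\psi_0(x)=\frac1{c'}\sum_p\omega(p)\frac{i\,\xi\cdot p}{|p|^2}\,\hat c(p)\,e^{ip\cdot x}=\sum_bc_b\,\mathcal K(x-b).
$$

A smooth dyadic decomposition of $\omega$ gives, with $|x|$ the periodic distance,

$$
|\nabla^j\mathcal K(x)|\le C(M^2+|x|)^{-1-j}(1+M^2|x|/L)^{-2},\qquad j\le2 .
$$

Hence $|\psi_0|\le CL/M^2$, $|\nabla\psi_0|\le C\beta$ and $|\nabla^2\psi_0|\le C/M^2$. It follows that $\nabla\psi=\nabla\psi_0(b)+o(1)$ on regular cells, and $|\nabla\psi|\le C|\nabla\psi_0(b)|+o(1)$ on the others. The Mikhlin multiplier theorem, transferred to the discrete torus [14], and (3.5) give

$$
\mathbb E\,\overline{|\nabla\psi_0|^4}\le C\,\mathbb E\,\overline{|c_b-c'|^4}\lesssim C\epsilon^2. \tag{4.10}
$$

The term $\mathcal J$ is negligible. To see this, write $\psi=\sum_bc_bg_b$, where $|\nabla g_b(x)|\le C(1+|x-b|)^{-2}$. Each $c_b$ is invariant under a global $\Omega$-rotation, so $|\partial_{g_{b'}}c_b|\le C(1+|b-b'|)^{-2}$. Therefore

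$$
\mathcal J=\sum_{b,b'}(\partial_{g_{b'}}c_b)(\partial_{g_b}c_{b'})\le CL^2=o(\beta L^2).
$$

Cells that are irregular, or on which (4.2) fails by more than $o(1)$, form a vanishing fraction. By (4.1) and (4.10) they contribute at most $o(1)$ to $\Gamma_B$. Thus (4.9) gives

$$
\Gamma_B\lesssim\mathbb E\,\overline{c_b|\xi+\nabla\psi_0|^2}\lesssim\mathbb E\,\overline{c_b}-\frac1{c'}\sum_{\mathcal W}(\xi\cdot\hat p)^2\,\mathbb E|\hat c(p)|^2+C\epsilon^{3/2}. \tag{4.11}
$$

The second step uses Parseval's identity, and (4.10) for the term $\overline{(c_b-c')|\nabla\psi_0|^2}$.

On the sphere, the function $\zeta=|\Omega n|^2$ satisfies $\Delta\zeta=4-2D\zeta$ and $|\nabla\zeta|^2=4\zeta(1-\zeta)$. By (4.3) and (4.4),

$$
\mathbb E\,\overline{c_b}\lesssim f_k(\zeta)+\epsilon(2-D\zeta)+C\epsilon u_k .
$$

Next apply (4.6) to $\hat c$, using the generator of the plane spanned by $n'$ and $\nabla\zeta$. For this plane $\bar\Gamma\lesssim\rho_k+Cu_k$. By (4.7), the term subtracted in (4.11) is at least

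$$
\frac1{c'}\cdot\frac\epsilon2\cdot\frac{4\rho_k^2\zeta(1-\zeta)-Cu_k}{\rho_k+Cu_k}\ge2\epsilon(1-\zeta)-C\epsilon u_k .
$$

If $\nabla\zeta=0$, then $\zeta=1$ and the final bound is trivial. Altogether,

$$
\Gamma_B\lesssim f_k(\zeta)-(D-2)\epsilon\zeta+C\epsilon u_k\le f_{k+1}(\zeta),
$$

provided $C_1\ge C$. This completes the induction. ∎

## 5. The susceptibility

Put $\Phi_k=A_k\sigma$, $Q_k=A_k[\sigma\sigma^T]$ and $t_k=\epsilon/\rho_k$. By (4.3), up to errors $O(\epsilon^{3/2})$,

$$
A_{k+1}n_k\simeq\big(1-\tfrac{D-1}2t_k\big)n_{k+1},
$$

$$
A_{k+1}\big[n_kn_k^T-\tfrac1DI\big]\simeq(1-Dt_k)\big(n_{k+1}n_{k+1}^T-\tfrac1DI\big).
$$

Averaging does not increase earlier errors, and there are $O(1/\epsilon)$ steps. Writing $n=n_K$, we obtain

$$
\Phi_K\simeq Yn+O(\sqrt\epsilon),\qquad Q_K-\tfrac1DI\simeq Z\big(nn^T-\tfrac1DI\big)+O(\sqrt\epsilon). \tag{5.1}
$$

Here $Y$ is a number bounded away from zero, and

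$$
Z=\prod_{k<K}(1-Dt_k)=\exp\Big(-\int_0^s\frac{D\,ds'}{1-(D-2)s'}\Big)+O(\epsilon)=\Psi(s)+O(\epsilon).
$$

It remains to show that $n$ lies in the easy plane. Fix a component $i\ne z$, and let $\mathcal L=\sum_x(\sigma^i_x\,\partial/\partial\sigma^z_x-\sigma^z_x\,\partial/\partial\sigma^i_x)$. On the torus, integration by parts gives

$$
\langle\mathcal LF\rangle=2\lambda\sum_y\langle F\,\sigma^i_y\sigma^z_y\rangle. \tag{5.2}
$$

Every monomial in the spin components has nonnegative expectation, as one sees by expanding $e^{\beta\sum\sigma_x\cdot\sigma_y}$.

Take $F=\sigma_0^i\sigma_0^z$ in (5.2). It follows that the spectral density of $\sigma^i\sigma^z$ is at most $1/(2\lambda)$. The momenta $|p|_\infty\le\sqrt\lambda/\beta$ thus have mass $o(1)$. By Lemma 2(b), the remaining momenta up to $\beta/\ell_K$ have mass $O(\epsilon)$. Hence $\langle(Q_K^{iz})^2\rangle\lesssim C\epsilon$, and (5.1) gives $\langle(n^in^z)^2\rangle\lesssim C\epsilon$.

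Now take $F=\Phi_K^i(\Phi_K^z)^3$. The right side of (5.2) is nonnegative, so

$$
\langle(\Phi_K^z)^4\rangle\le3\langle(\Phi_K^i\Phi_K^z)^2\rangle\lesssim C\epsilon .
$$

Therefore $\langle(n^z)^2\rangle\lesssim C\sqrt\epsilon$. Insert this into (5.1), use $\langle(\sigma^z)^2\rangle=\langle Q_K^{zz}\rangle$, and let $\epsilon\to0$ after $\beta\to\infty$. The result is

$$
\langle1-(\sigma^z)^2\rangle_\lambda\to\kappa(s):=1-\frac{1-\Psi(s)}D . \tag{5.3}
$$

By convexity, for $0<c<1$,

$$
(1-c)\langle1-(\sigma^z)^2\rangle_{c\lambda}\le P_a(\lambda)/\lambda\le\langle1-(\sigma^z)^2\rangle_\lambda .
$$

Replacing $\lambda$ by $c\lambda$ does not change $s$, so $P_a(\lambda)/\lambda\to\kappa(s)$. The ratio $P_a(\lambda)/\lambda$ increases with $\lambda$ and lies between $1-1/D$ and $1$. These are the limits of $\kappa$ at the two ends of the interval $0<s<1/(D-2)$. The convergence therefore extends to all $s\in[0,\infty]$.

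*Proof of the Theorem.* It suffices to consider sequences with $\beta\to\infty$ along which $h$ converges and $s$ converges in $[0,\infty]$. We claim that $P(h)/(\beta h^2)\to\kappa(s)$.

If the limit of $s$ is positive, this follows from Proposition 1. If $s\to0$, the upper bound is (2.1). The lower bound follows from Proposition 1 when $h\to0$. When $h$ has a positive limit, it follows by restricting the spins to lie within $1/\beta$ of the canted ground state $\delta_e=he_z$, which gives $P(h)\ge\beta h^2-C\ln\beta$.

The claim also applies to $ch$, for fixed $c$ near one. Hence $P(ch)/(\beta h^2)\to c^2\kappa(s)$. By convexity the derivatives at $c=1$ converge, so $4m/h\to2\kappa(s)$. This is (1.3). ∎

## 6. Discussion

Since (1.3) is uniform in $h$, it proves for every $D$ that $m/H$ tends to $1/(2|J_0|)$ when $T\to0$ is taken first, and to $(1-1/D)/(2|J_0|)$ when $H\to0$ is taken first. In the two physical cases it reads

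$$
D=3:\quad\frac mh=\frac13+\frac16\Big[1-\frac{2\theta}{3\pi}\ln\frac1h\Big]_+^3+o(1),
$$

$$
D=2:\quad\frac mh=\frac14\big(1+h^{2\theta/\pi}\big)+o(1).
$$

For $x=Ds<1$, expansion of the limiting function in $1/D$ gives

$$
\frac12\Big[1-\frac xD+\frac2{D^2}\big(x+(1-x)\ln(1-x)\big)+O(D^{-3})\Big].
$$

The first-order term is Garanin's result (1.2). Contrary to the argument of ref. [2], the singular term does have corrections of order $1/D^2$. They leave both end values unchanged.

These corrections remove the kink in (1.2) and move the end of the crossover up in temperature by the factor $D/(D-2)$. For $D=3$, at the position $s=1/3$ of the kink, the exact limit is $31/81$ rather than $1/3$. For $D=2$ the zero-field value is reached only as $s\to\infty$.

Several tools used above have precedents. Lemma 1 extends the infrared bound of ref. [12] to nonlinear functions, and is a discrete-time analogue of the estimate of Lyons and Zheng [15]. Lemma 3 is in the spirit of the use of sum rules by Kennedy, Lieb and Shastry [16]. Boundary-twist stiffnesses of subdivided squares appear in ref. [5]. Inequality (4.9) is of the type introduced by Ball, Barthe and Naor [17], and $\psi_0$ is the usual first-order corrector for a weakly inhomogeneous conductor.

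The theorem gives the leading term as $T\to0$, without a rate of convergence. It controls $\partial m/\partial h$ only after averaging over an interval $[h,ch]$ with fixed $c>1$. The regular corrections in $\theta$, the vicinity of the saturation field and the linear chain, all treated to first order in $1/D$ in ref. [1], are not covered here.

## Appendix: A nonlinear infrared bound

Let $\sigma$ and $\sigma'$ be the configurations of two adjacent rows. For every real polynomial $G$,

$$
\big\langle(G(\sigma)-G(\sigma'))^2\big\rangle\le\sum_{j\ge1}\frac{\beta^{-j}}{j!}\big\langle|\nabla^jG|^2\big\rangle. \tag{A.1}
$$

On a finite torus the joint density of the two rows is $R(\sigma,\sigma')e^{\beta\sigma\cdot\sigma'}$. The kernel $R$, a product of the remaining transfer matrices, is positive semidefinite. By linearity we may take $R=r(\sigma)r(\sigma')$ with $r$ real.

Introduce one boson mode for each spin component in the row. The coherent states $|\sigma\rangle=e^{\sqrt\beta\,\sigma\cdot a^*}|0\rangle$ satisfy $a|\sigma\rangle=\sqrt\beta\,\sigma|\sigma\rangle$ and $\langle\sigma|\sigma'\rangle=e^{\beta\sigma\cdot\sigma'}$. Put $\mathsf v=\int r(\sigma)|\sigma\rangle\,d\sigma$ and $\mathsf B=G(a/\sqrt\beta)$. Then

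$$
\|\mathsf B\mathsf v\|^2=\langle G(\sigma)G(\sigma')\rangle,\qquad(\mathsf v,\mathsf B^2\mathsf v)=\langle G(\sigma)^2\rangle .
$$

Normal ordering of $\mathsf B\mathsf B^*$ gives

$$
\|\mathsf B^*\mathsf v\|^2=\sum_{j\ge0}\frac{\beta^{-j}}{j!}\big\langle\nabla^jG(\sigma)\cdot\nabla^jG(\sigma')\big\rangle .
$$

Expanding $\|(\mathsf B-\mathsf B^*)\mathsf v\|^2\ge0$, we find that the left side of (A.1) is at most the sum of the terms with $j\ge1$. The Schwarz inequality yields (A.1), which passes to infinite volume.

To prove Lemma 1, take $G=\sum_xg(x)U(x)$ with $g$ finitely supported on the row. Complex $g$ are handled through their real and imaginary parts. The left side of (A.1) is $\int2(1-\alpha)|\hat g(q)|^2d\nu_U$. By stationarity, the term $j=1$ is $\beta^{-1}\int|\hat g|^2\mathcal D_U\,dq/2\pi$.

The degree of $U$ and the sum of the absolute values of its coefficients are bounded uniformly in $\beta$. Young's inequality therefore bounds the remaining terms by $C\beta^{-2}\sum|g|^2$. Since $g$ is arbitrary, Lemma 1 follows. ∎
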